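\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{notation}[thm]{Notation}

\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\proj}{\operatorname{Proj}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
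\newcommand{\rdown}[1]{\lfloor{#1}\rfloor}

\begin{document}

\title{Sources and gluing in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $C$ be a stable curve and $\bar C$ its normalization. The preimages of the nodes form a divisor $\bar D\subset\bar C$ with an involution $\tau$. One recovers $C$ from the pluricanonical forms whose residues match:
$$
C=\proj\ \bigoplus_{j\ge0}\bigl\{s\in H^0\bigl(\bar C,\omega_{\bar C}(\bar D)^{2j}\bigr):\ \operatorname{Res}s \text{ is $\tau$-invariant}\bigr\}.
$$
In higher dimensions $\tau$ acts only on the normalization of $\bar D$. It may then identify infinitely many points, and it is not clear that there are enough such forms. In characteristic 0 this problem was solved by Koll\'ar \cite{Kol16}. He attaches to each lc center a birational class, its \emph{source}, and shows that the identifications are induced by automorphisms of sources. The resulting gluing theorem is the step that leads from normal varieties to all stable varieties in the proof of stable reduction.

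The proof rests on dlt models, the minimal model program (MMP) and vanishing theorems. For this reason its arithmetic versions have been confined to low dimensions. Filipazzi and Waldron \cite{FW} link the minimal lc centers of threefolds in characteristic $p>5$. Posva proves the gluing theorem for surfaces in characteristic $p$, for threefolds if $p>5$ \cite{Pos-a}, and for families of surfaces in mixed characteristic \cite{Pos-b}. See \cite{AP,Qin} for further results on threefolds.

We construct sources, and glue stable families over $\ZZ$ and $\ZZ_p$, in every dimension and every residue characteristic. In residue characteristic $p$ we use no MMP, and resolution only for 2-dimensional schemes.

Throughout, $\Lambda$ is an excellent Dedekind domain whose maximal ideals are nonzero and have perfect residue fields of positive characteristic. Its fraction field is $F$. An integral $\Lambda$-scheme is \emph{vertical} if it lies in a closed fiber. For us a source is a function field with a pluricanonical form, obtained by taking Poincar\'e residues for as long as possible; see Definitions \ref{logfield} and \ref{cls}. The basic example of a crepant log structure is the identity map of an lc pair.

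\begin{thm}\label{main}
Let $f:(X,\Delta)\to Y$ be a crepant log structure of finite type over $\Lambda$. Let $y\in Y$ be a point that lies on a vertical lc center, and $(S,\sigma_S)$ a source at $y$.
\begin{enumerate}
\item (Uniqueness of sources) Every source at $y$ is isomorphic to $(S,\sigma_S)$ over $\cO_{Y,y}$.
\item (Minimal centers) The closure $Z$ of the image of $\spec S\to Y$ is the smallest lc center through $y$. It is geometrically unibranch at $y$.
\item (Galois property) The algebraic closure $E$ of $k(Z)$ in $S$ is a normal extension of $k(Z)$. Every element of $\aut(E/k(Z))$ extends to an automorphism of $(S,\sigma_S)$.
\item (Adjunction) Let $D$ be a component of $\rdown\Delta$, let $D^n\to Y_D\to Y$ be the Stein factorization of its normalization, and let $y'\in Y_D$ lie over $y$. Then every source of $\bigl(D^n,\diff_{D^n}(\Delta-D)\bigr)\to Y_D$ at $y'$ is a source at $y$.
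\end{enumerate}
\end{thm}

In the next two theorems we assume in addition that $\operatorname{char}F\neq2$ and that \emph{the residue fields of $\Lambda$ are algebraic over finite fields}. For instance, $\Lambda$ can be the ring of integers of a number field or of a $p$-adic field, including $p=2$. Stable families are recalled in Definition \ref{families}.

\begin{thm}[Gluing]\label{glue}
A stable pair over $F$ extends to a stable family over $\Lambda$ iff its normalization does. If $\operatorname{char}F=0$, then normalization gives a bijection
$$
\left\{\begin{array}{c}\text{stable families}\\ (X,\Delta)\text{ over }\Lambda\end{array}\right\}
\ \cong\
\left\{\begin{array}{c}\text{stable families }(\bar X,\bar D+\bar\Delta)\text{ over }\Lambda,\ \bar X\text{ normal,}\\
\text{with an involution $\tau$ of }(\bar D^n,\diff_{\bar D^n}\bar\Delta)\\
\text{that is not the identity on any component}\end{array}\right\}.
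$$
\end{thm}

\begin{thm}[Semi-ampleness]\label{semiample}
Let $(X,\Delta)$ be a locally stable family over $\Lambda$. Then $K_X+\Delta$ is semi-ample iff it is semi-ample on the normalization of $X$ and on the generic fiber. If $\operatorname{char}F=0$, the normalization alone suffices.
\end{thm}

Thus stable reduction over $\Lambda$ is a question about normal varieties only. We do not address that question. Nor do we construct dlt models of sources or $\PP^1$-links between them. The condition on the residue fields is used once, in Lemma \ref{finite.classes}, where it replaces the finiteness of pluricanonical representations.

Section 2 reduces the uniqueness of sources to Theorem \ref{link}, which compares two lc places $v,w$. The idea is that $v$ and $w$ become two divisors on their joint Rees algebra, and these divisors cross normally somewhere. To find the crossing we study the filtration that $w$ induces on the graded ring of $v$, a ring of characteristic $p$. By Bhatt's theorem \cite{Bha}, this integer-valued filtration comes arbitrarily close to its own asymptotic limit. The extremal valuations of the limit are therefore integer-valued too, and they turn out to be divisorial. Sections 3 and 4 contain the tools and Section 5 the argument. Theorem \ref{main} is proved in Section 6, and Theorems \ref{glue} and \ref{semiample} in Section 7.

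Several ingredients have earlier origins. Joint Rees algebras of two valuations were used in K-stability by Blum and Xu \cite{BX}. The log discrepancy in Section 3 is a version of those of Temkin \cite{Tem} and Canton \cite{Can}. The proof of Proposition \ref{lift} is the restriction argument of \cite{MSTWW,BMP}. The use of \'etale neighborhoods and groupoids in Sections 6 and 7 follows \cite{Kol16}.

\section{Log fields and their sources}

\begin{notation}
Schemes are of finite type over $\Lambda$, or localizations of such, unless they are visibly constructed otherwise. For integral $X$, the dualizing sheaf $\omega_X$ is taken relative to $\Lambda$. Its generic stalk $\omega_L$ depends only on the function field $L$. If $L$ is vertical, over the residue field $k$, we identify $\omega_L$ with the top differential forms of $L/k$. The \emph{dimension} of $L$ is its transcendence degree over $k$ if it is vertical, and its transcendence degree over $F$ plus 1 otherwise.

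We fix an even integer $m>0$ and use only $m$-canonical forms, so Poincar\'e residues carry no sign.
\end{notation}

\begin{defn}[Log fields]\label{logfield}
Let $R$ be a $\Lambda$-algebra essentially of finite type. A \emph{log field} over $R$ is a pair $(L,\sigma)$, where $L$ is a field essentially of finite type over $R$ and $0\ne\sigma\in\omega_L^{\otimes m}$. We often omit $\sigma$. We write $L(s)$ for the log field $\bigl(L(s),\sigma\otimes(\dlog s)^m\bigr)$, where $s$ is a variable.

A valuation $v:L^*\twoheadrightarrow\ZZ$ is \emph{divisorial} if its valuation ring $\cO_v$ is essentially of finite type over $\Lambda$. By Zariski's lemma, this holds iff its residue field $\kappa(v)$ has dimension $\dim L-1$. In particular, the restriction of $v$ to a subfield is trivial or a multiple of a divisorial valuation. We say that $v$ is \emph{over} $R$ if it is nonnegative on the image of $R$. Its log discrepancy is
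$$a(v,\sigma):=1+\tfrac1m\ord_v\sigma .$$

The log field is \emph{lc} if $a(v,\sigma)\ge0$ for every divisorial $v$ over $R$. Such a $v$ is an \emph{lc place} if $a(v,\sigma)=0$. In that case the Poincar\'e residue $\sigma_v$ makes $\kappa(v)$ a log field over $R$, the \emph{residue} of $L$ at $v$.

A \emph{source} of $L$ is the last term of a chain $L=L_0,L_1,\dots,L_r$, where each $L_{i+1}$ is a residue of $L_i$ and $L_r$ has no lc places. Sources exist since the dimension drops at each step.
\end{defn}

\begin{defn}[Crepant log structures]\label{cls}
A \emph{crepant log structure} is a projective morphism $f:(X,\Delta)\to Y$ of normal integral schemes such that $f_*\cO_X=\cO_Y$, the pair $(X,\Delta)$ is lc with $\Delta\ge0$, and $\omega_X^{[m]}(m\Delta)$ is the pull-back of a line bundle on $Y$. Its \emph{lc centers} are the images in $Y$ of the lc centers of $(X,\Delta)$.

A generator $\sigma$ of this line bundle at $y\in Y$ makes $k(X)$ an lc log field over $\cO_{Y,y}$. Its sources are the \emph{sources at $y$}. Changing $\sigma$ by a unit multiplies all residues by that unit.
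\end{defn}

In characteristic 0, the function fields of the minimal lc centers over $y$ of a dlt model are sources in this sense.

\begin{lem}\label{adj}
Let $L$ be lc over $R$ and $v$ an lc place. Then $\kappa(v)$ is lc over $R$. If $\bar v$ is an lc place of $\kappa(v)$, then $L$ has an lc place with residue $\kappa(\bar v)(s)$.
\end{lem}

\begin{proof}
Let $\bar v$ be any divisorial valuation of $\kappa(v)$ over $R$. Take a normal affine model of $L$ over $R$ on which $v$ is a divisor. Adjoin lifts of generators of $\cO_{\bar v}$ and normalize. This gives a model with a codimension 2 point at which the divisor $v$ has local ring $\cO_{\bar v}$.

By resolution in dimension 2 \cite{Lip}, we may assume that this point is regular, with parameters $y_1,y_2$, that $v=\ord_{y_1}$, and that $\dv\sigma$ is supported on $(y_1y_2=0)$. Then $a(\bar v,\sigma_v)=a(\ord_{y_2},\sigma)\ge0$. If this number is 0, blow up the point. The exceptional divisor is an lc place with residue $\kappa(\bar v)(y_1/y_2)$.
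\end{proof}

\begin{lem}\label{var}
If $L$ is lc over $R$, then so is $L(s)$, and the two have the same sources.
\end{lem}

\begin{proof}
Let $u$ be a divisorial valuation of $L(s)$ over $R$. If $u$ is trivial on $L$, it is a point of $\PP^1_L$. It has log discrepancy 1, except for the lc places $0$ and $\infty$, whose residue is $L$.

Otherwise $u|_L=ev$ with $v$ divisorial. The sections $0,\infty$ and the closed fiber form an snc divisor on $\PP^1_{\cO_v}$. Let $a_0(u)\ge0$ be the log discrepancy of $u$ with respect to it. The log discrepancy of $u$ for $L(s)$ is $e\cdot a(v,\sigma)+a_0(u)\ge0$. It vanishes iff $v$ is an lc place and $u$ is the closed fiber or arises by repeatedly blowing up nodes. The residue is then $\kappa(v)(s')$.

So $L$ is a residue of $L(s)$, and every other residue has the form $\kappa(v)(s')$. By induction on the dimension, $\kappa(v)(s')$ and $\kappa(v)$ have the same sources.
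\end{proof}

\begin{cor}\label{onestep}
Let $L$ be lc and $S\ne L$ a source. Then $L$ has an lc place with residue $S(s_1,\dots,s_r)$ for some $r\ge0$. Every source of this residue is isomorphic to $S$.
\end{cor}

\begin{proof}
Use Lemma \ref{adj} and induction on the length of the chain, then Lemma \ref{var}.
\end{proof}

The following is the main technical result. It is proved in Section 5.

\begin{thm}\label{link}
Let $R$ be a local ring of a normal, finitely generated $\Lambda$-domain $R_0$, with fraction field $K$. Assume that $(K,\sigma)$ is lc over $R_0$ and that $\sigma$ vanishes along no prime divisor of $\spec R$. Let $v,w$ be lc places over $R$, with $\kappa(v)$ vertical. Then $\kappa(v)$ and $\kappa(w)$ have isomorphic sources over $R$; that is, some source of one is isomorphic to some source of the other.
\end{thm}

\begin{cor}\label{unique}
Let $f:(X,\Delta)\to Y$ be a crepant log structure. If one source at $y\in Y$ is vertical, then all sources at $y$ are isomorphic over $\cO_{Y,y}$.
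\end{cor}

\begin{proof}
First let $(K,\sigma)$ and $R$ be as in Theorem \ref{link}, with a vertical source $S$ and another source $S'$. We may assume that $K$ has an lc place. Choose lc places for $S$ and $S'$ as in Corollary \ref{onestep}. Theorem \ref{link} then gives $S\cong S'$.

In general, replace $Y$ by an affine neighborhood of $y$ on which $\sigma$ is a generator. Let $H$ be an ample Cartier divisor on $X$ and set $R_0:=\bigoplus_{j\ge0}H^0(X,jH)$. Let $R$ be its local ring at the point $y$ of the vertex. The fraction field is $k(X)(s)$, which is lc by Lemma \ref{var}. Its form has no zeros on $\spec_X\bigoplus_j\cO_X(jH)$. This scheme is proper and birational over $\spec R_0$, so there are no zeros on $\spec R_0$ either.

The zero section is an lc place over $R$ with residue $k(X)$, and $R$ acts on $k(X)$ through its quotient $\cO_{Y,y}$. Hence the sources at $y$ are sources of $k(X)(s)$ over $R$, and the first case applies.
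\end{proof}

\section{Log discrepancies in characteristic $p$}

\begin{defn}\label{Jx}
Let $(L,\sigma)$ be a log field of transcendence degree $n\ge1$ over a perfect field $k$ of characteristic $p$. For a $p$-basis (that is, a separating transcendence basis) $x=(x_1,\dots,x_n)$ write
$$
\dlog x:=\dlog x_1\wedge\dots\wedge\dlog x_n,\qquad
\sigma=J_x\cdot(\dlog x)^m,\qquad \partial_i:=x_i\tfrac{\partial}{\partial x_i}.
$$
For a real valuation $u$ of $L$ that is trivial on $k$ set
$$a(u,\sigma):=\sup_x\tfrac1m u(J_x).$$
For divisorial $u$ this agrees with Definition \ref{logfield}. Indeed, $\dlog x$ has at most a simple pole along $u$. It has a pole if $x$ consists of a uniformizer and lifts of a $p$-basis of $\kappa(u)$.

We call $x$ \emph{$\epsilon$-good} for $u$ if $u(\partial_if)\ge u(f)-\epsilon$ for all $i$ and all $f\in L$.
\end{defn}

\begin{lem}\label{good}
\begin{enumerate}
\item If $\frac1mu(J_x)\ge a(u,\sigma)-\epsilon$, then $x$ is $\epsilon$-good.
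\item If $x$ is $\epsilon$-good, then $a(u,\sigma)\le\frac1mu(J_x)+n\epsilon$.
\item Let $x$ be $\epsilon$-good and $q$ a power of $p$. Write $f=\sum_I f_I^qx^I$, where $0\le I_i<q$. Then $u(f_I^qx^I)\ge u(f)-n(q-1)\epsilon$.
\item If $x$ is $0$-good, then $u$ is monomial on $k[x]$.
\end{enumerate}
\end{lem}

\begin{proof}
For another $p$-basis $x'$ we have $J_{x'}=J_x\cdot\det(\partial_ix'_j/x'_j)^{-m}$. This gives (2). It also gives (1): if $\partial_if\neq0$, replace $x_i$ by $f$.

For $q=p$, the term $f_I^px^I$ is obtained from $f$ by applying $\prod_i\bigl(1-(\partial_i-I_i)^{p-1}\bigr)$. This proves (3) for $q=p$. The general case follows by applying induction to the $f_I$. For (4), apply (3) to a polynomial of degree $<q$.
\end{proof}

The next result says that an lc log field has no valuations of negative log discrepancy, divisorial or not.

\begin{prop}\label{approx}
Assume that $a(u,\sigma)<0$, and let $f_1,\dots,f_r\in L^*$ satisfy $u(f_i)\ge0$. Then there is a divisorial valuation $u'$ with $a(u',\sigma)<0$ and $u'(f_i)\ge0$ for every $i$.
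\end{prop}

\begin{proof}
Choose a rational $\rho>0$ with $a(u,\sigma)+n\rho<0$. By (\ref{good}.1) there is an $\epsilon$-good $x$ with $np\epsilon<\rho$. Let $\theta:L\to L[[z_1,\dots,z_n]]$ be the Taylor homomorphism, given by $\theta(x_i)=x_i(1+z_i)$ and $\theta\equiv\mathrm{id}$ modulo $(z)$.

If $q>|N|$, the coefficient of $z^N$ in $\theta(f)$ is $\sum_I\binom INf_I^qx^I$. For $N\ne0$ we can take $q\le p|N|$. By (\ref{good}.3), this coefficient then has value at least $u(f)-np\epsilon|N|$. Let $u_\rho$ be the Gauss extension of $u$ to $L(z)$ with $u_\rho(z_i)=\rho$. We conclude that $\theta$ embeds $L$ into the completion of $L(z)$ and that
$$u_\rho\bigl(\theta(f)-f\bigr)>u(f)\quad\text{for all } f\in L^*.$$

Next we show that such an embedding persists when $u$ is perturbed. Write $L=k(x)(\xi)$ and let $P\in k(x)[T]$ be the minimal polynomial of $\xi$. For $h\in\{J_x,f_1,\dots,f_r\}$ write $h=Q_h(\xi)$ with $Q_h\in k(x)[T]$. Apply $\theta$ to the coefficients and, for a truncation $\xi_0\in L[z]$ of $\theta(\xi)$, expand
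$$P^\theta(\xi_0+T)=\sum c_jT^j,\qquad Q_h^\theta(\xi_0+T)-h=\sum c_{h,j}T^j .$$
The polynomial $P$ is separable. So if we first take $\delta$ large and then the truncation long, we have
\begin{gather*}
u_\rho(c_0)>u_\rho(c_1)+\delta,\qquad u_\rho(c_j)+(j-1)\delta>u_\rho(c_1)\quad(j\ge2),\\
u_\rho(c_{h,j})+j\delta>u(h)\quad(j\ge0).
\end{gather*}

These inequalities, together with $\frac1mu(J_x)+n\rho<0$, are open conditions on the values of finitely many elements of $L^*$. Add the $f_i$ to this list. The possible vectors of values form a rational polyhedral fan \cite{BG}, and its nonzero rational points come from rational multiples of divisorial valuations \cite[Lemma 2.2]{Tev}. Hence there is such a multiple $u_1$ that satisfies all the inequalities and also $u_1(f_i)\ge0$.

By Hensel's lemma, $P^\theta$ has a root $\xi_1$ in the $(u_1)_\rho$-completion of $L(z)$ with $(u_1)_\rho(\xi_1-\xi_0)>\delta$. Let $\theta_1$ be the embedding of $L$ that equals $\theta$ on $k(x)$ and sends $\xi$ to $\xi_1$. Set $u':=(u_1)_\rho\circ\theta_1$. The last group of inequalities gives $u'(h)=u_1(h)$ for our elements $h$; in particular $u'$ is not trivial. Since $\theta_1(L)$ lies in a finite extension of $L(z)$, the valuation $u'$ is a multiple of a divisorial one.

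The derivations $(1+z_i)\frac{\partial}{\partial z_i}$ lower $(u_1)_\rho$ by at most $\rho$. They extend to the completion, and restrict to the $\partial_i$ on $\theta_1(L)$. So $x$ is $\rho$-good for $u'$, and $a(u',\sigma)<0$ by (\ref{good}.2).
\end{proof}

\section{Lifting residues}

For a domain $A$, let $A^+$ be its integral closure in an algebraic closure of its fraction field. We use the following theorem of Bhatt \cite[Thm.~5.1]{Bha}, which in characteristic $p$ is due to Hochster and Huneke \cite{HH}.

\begin{thm}\label{bhatt}
Let $(A,\fn)$ be an excellent normal local domain with residue characteristic $p>0$. Then $H^i_\fn(A^+)=0$ for $i<\dim A$. \qed
\end{thm}

For a finite extension of domains $D\subset D'$, let $\tr:\omega_{D'}=\Hom_D(D',\omega_D)\to\omega_D$ be the trace. We extend it to rational forms.

\begin{prop}\label{lift}
Let $(A,\fn)$ be a normal local domain, essentially of finite type over $\Lambda$. Let $\fp$ be a height 1 prime such that $D:=A/\fp$ is vertical. Fix a prime $\fp^+\subset A^+$ over $\fp$, so that $D^+=A^+/\fp^+$. Let $z$ be an $m$th root of a rational function that is a unit at $\fp$, and $\bar z$ its residue at $\fp^+$.

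Let $\bar\eta$ be a rational top form on $D$. Assume that $\bar\eta\in\tr(\bar z\,\omega_{D'})$ for all sufficiently large normal finite extensions $D'\subset D^+$ of $D$. Then $\bar\eta$ is the residue of a section of $\omega_A(D-\rdown{\dv z})$.
\end{prop}

\begin{proof}
Set $d:=\dim A$, $I:=A(\rdown{\dv z})$, $I':=A(\rdown{\dv z}-D)$ and $\bar I:=I/I'$. Multiplication by $z$ gives a commutative diagram
$$
\begin{array}{ccccccccc}
0&\to&I'&\to&I&\to&\bar I&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&\fp^+&\to&A^+&\to&D^+&\to&0.
\end{array}
$$
If $\bar\eta=\tr(\bar z\vartheta)$ with $\vartheta\in\omega_{D'}$, then multiplication by $\bar\eta$ is the composite
$$\bar I\xrightarrow{\ \bar z\ }D'\xrightarrow{\ \vartheta\ }\omega_D. \eqno{(\ref{lift}.1)}$$
In particular $\bar\eta\in\Hom(\bar I,\omega_D)$.

By local duality, the completion of the residue map $\Hom(I',\omega_A)\to\Hom(\bar I,\omega_D)$ is the Matlis dual of the connecting map $\delta:H^{d-1}_\fn(\bar I)\to H^d_\fn(I')$. So it is enough to show that $\bar\eta$ kills $\ker\delta$.

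A class in $\ker\delta$ comes from $H^{d-1}_\fn(I)$. Its image in $H^{d-1}_\fn(D^+)$ therefore comes from $H^{d-1}_\fn(A^+)$, which is zero by Theorem \ref{bhatt}. Hence the class dies in $H^{d-1}_\fn(D')$ for large $D'$, and $\bar\eta$ kills it by (\ref{lift}.1).
\end{proof}

Logarithmic forms satisfy the assumption up to an arbitrarily small loss.

\begin{lem}\label{trace}
Let $D$ be a domain essentially of finite type over a perfect field $k$ of characteristic $p$. Let $x$ be a $p$-basis of its fraction field, and $0\neq c\in D$ an element with $x_i^{\pm1}\in D[1/c]$. Let $\epsilon>0$ be rational and $D'$ a normal finite extension of $D$ that contains $c^\epsilon$. Then $\dlog x\in\tr(c^{-\epsilon}\omega_{D'})$.
\end{lem}

\begin{proof}
The image of $\omega_{D'}[1/c]$ under the trace is a nonzero $D[1/c]$-module, and $D$ is algebraic over $k[x]$. So there is a $\vartheta\in\omega_{D'}[1/c]$ with $\tr\vartheta=h\dlog x$ and $0\ne h\in k[x]$. After dividing by one of the terms of $h$, we may assume that $h$ is a Laurent polynomial with constant term 1.

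The Cartier operator $C$ preserves $\omega_{D'}$ and commutes with the trace. For $e\gg0$ we have $C^e(h\dlog x)=\dlog x$. If $\vartheta\in c^{-N}\omega_{D'}$ and $p^e\epsilon\ge N$, then $C^e\vartheta\in c^{-\epsilon}\omega_{D'}$.
\end{proof}

\section{Linking of lc places}

In this section we prove Theorem \ref{link} and keep its notation.

\begin{say}[The joint Rees algebra]\label{rees}
Extend $v$ and $w$ to Gauss valuations $\tilde v,\tilde w$ of $K(t,s)$ by setting $\tilde v(t)=\tilde w(s)=1$ and $\tilde v(s)=\tilde w(t)=0$. These are lc places for the form $\tilde\sigma:=\sigma\otimes(\dlog t\wedge\dlog s)^m$. Their residues are obtained from $\kappa(v)$ and $\kappa(w)$ by adding two variables. Set
$$
\cR:=R[t^{\pm1},s^{\pm1}]\cap\cO_{\tilde v}\cap\cO_{\tilde w}
=\bigoplus_{a,b\in\ZZ}\{f\in R: v(f)\ge a,\ w(f)\ge b\}\cdot t^{-a}s^{-b}.
$$
This is a normal ring, possibly not Noetherian. The centers of $\tilde v$ and $\tilde w$ on it are $t\cR$ and $s\cR$.

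Let $G:=\operatorname{gr}_vR$. It is a domain over a residue field $k$ of $\Lambda$. Its fraction field $L$ is obtained from $\kappa(v)$ by adding one variable, and $\kappa(\tilde v)=L(s)$ as log fields. By Lemmas \ref{adj} and \ref{var}, $L$ is lc over $R_0$. From now on $J_x$ and $a(u)$ refer to the form of $L$. We have
$$\cG:=\cR/t\cR=\bigoplus_{b\in\ZZ}G^bs^{-b},$$
where $G^b\subset G$ is the ideal spanned by the initial forms of the $f\in R$ with $w(f)\ge b$. For $y\in G$ set
$$\ell(y):=\sup\{b:y\in G^b\},\qquad \bar\ell(y):=\lim_j\ \ell(y^j)/j .$$
Since $R$ is local, the centers of $v$ and $w$ meet, so $\ell(1)=0$.

We claim that $\ell(y)<\infty$ for $y\ne0$. Let $I_b:=\{f\in R:w(f)\ge b\}$. The completion $\hat R$ is a domain. It embeds in the localization of $\cO_w\otimes_R\hat R$ at a prime over the closed point of $\spec\cO_w$, which is a Noetherian local ring. Hence $\bigcap_bI_b\hat R=0$. By Chevalley's lemma, every power of the maximal ideal of $R$ contains some $I_b$. The claim now follows from Krull's intersection theorem.

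By a \emph{model} we mean a normal, bigraded, finitely generated $R[t,s]$-subalgebra $A\subset\cR$ on which the centers of $\tilde v$ and $\tilde w$ are divisors. We call these divisors $D$ and $D_w$, and also write $D\subset\cG$ for the coordinate ring of the first one. Every finite subset of $\cR$ lies in a model, and $A[1/ts]=R[t^{\pm1},s^{\pm1}]$.
\end{say}

Let $x$ be a $p$-basis of $L$ and $0\ne y\in G$. We call $(x,y)$ \emph{admissible} if
$$Y:=J_xy^m\in G\quad\text{and}\quad x_i^{\pm1}\in G[1/Y]\ \text{ for all } i.$$
Every $x$ is part of an admissible pair. If $(x,y)$ is admissible, then so is $(x,gy)$ for every nonzero $g\in G$.

The next inequality passes from the asymptotic order $\bar\ell$ to the actual order $\ell$.

\begin{prop}\label{exact}
If $(x,y)$ is admissible, then $m\,\ell(y)\ge\bar\ell(Y)$.
\end{prop}

\begin{proof}
Let $b\ge1$ be an integer with $\bar\ell(Y)>m(b-1)$. We must show that $y\in G^b$. Choose a rational $0<\epsilon<1/m$ with $(\frac1m-\epsilon)\bar\ell(Y)>b-1+\epsilon$. Then some power of
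$$\beta:=Y^{\frac1m-\epsilon}s^{1-b-\epsilon}$$
lies in $\cG$. Set $c:=sY$. Choose a model $A$ such that $D$ contains this power of $\beta$ and $Y$, and such that $x_i^{\pm1}\in D[1/c]$. Since $R$ is local, $A$ has a maximal ideal $\fn$ that contains all proper homogeneous ideals. We work on $A_\fn$.

Choose a rational top form $\eta_1$ on $A$ with a simple pole along $D$ and residue $\bar\eta_1$. Write $\tilde\sigma=g\eta_1^m$, so that $g$ is a unit along $D$. Set $z:=g^{-1/m}s^{b-1}$ and $\bar\eta:=y\bar\eta_1$. Taking residues gives $\bar g\bar\eta_1^m=J_x(\dlog x\wedge\dlog s)^m$. Thus $\bar\eta=h\cdot\dlog x\wedge\dlog s$, where $h\in L(s)$ satisfies $(h/\bar z)^m=Ys^{m(1-b)}$. Up to a root of unity, this says
$$h\,c^{-\epsilon}=\bar z\,\beta .$$
The element $\beta$ is integral over $D$. So Lemma \ref{trace}, applied to the $p$-basis $(x,s)$, shows that $\bar\eta\in\tr(\bar z\,\omega_{D'})$ for all large $D'$.

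By Proposition \ref{lift} there is a rational function $f$, regular along $D$ with $f|_D=y$, such that $\ord_P(f\eta_1)>\ord_Pz-1$ for every prime divisor $P\ne D$ of $A_\fn$. Equivalently,
$$\ord_Pf>(b-1)\ord_Ps-a(P,\tilde\sigma).$$
If $P\not\subset(ts=0)$, then $a(P,\tilde\sigma)\le1$ because $\sigma$ has no zeros; hence $\ord_Pf\ge0$. For $P=D_w$ we get $\tilde w(f)\ge b$.

These bounds, the condition $\tilde v(f)\ge0$, and the bounds along the other components of $(ts=0)$ define a finitely generated graded $A$-module $N\subset s^b\cR$ with $f\in N_\fn$. Let $\bar N\subset G[s^{\pm1}]$ be its image modulo $t$. Then $y\in\bar N_\fn$. The associated primes of the graded module $G[s^{\pm1}]/\bar N$ are contained in $\fn$, so $y\in\bar N\subset s^b\cG$. This means that $y\in G^b$.
\end{proof}

\begin{say}[Extremal valuations]\label{extremal}
Fix an admissible pair $(x^0,y_0)$ and write $Y_0=J_{x^0}y_0^m$. For $0\ne y\in G$, Proposition \ref{exact} gives $\bar\ell(y)\le\ell(y_0y)<\infty$.

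Let $M$ be the Berkovich spectrum of $(G,e^{-\ell})$. It is the set of semivaluations $u:G\to[0,\infty]$ with $u\ge\ell$, with the topology of pointwise convergence. It is compact and nonempty, and $\bar\ell(y)=\min_{u\in M}u(y)$ for all $y$ \cite[Thms.~1.2.1, 1.3.1]{Ber}. By Zorn's lemma there is a minimal closed subset $\Gamma\subset M$ on which all these minima are attained. By minimality:
\begin{quote}
(\ref{extremal}.1) If $V\subset\Gamma$ is open and nonempty, there is a nonzero $g\in G$ whose minimum on $\Gamma$ is attained only in $V$.
\end{quote}

Let $u\in\Gamma$ and let $(x,y_1),\dots,(x,y_r)$ be admissible, with $Y_i=J_xy_i^m$ and $u(y_i)<\infty$. Take real numbers $\lambda_i<u(Y_i)/m$ and $\epsilon>0$. We claim that there is a $g\neq0$ such that
$$\lambda_i\ \le\ \ell(g^jy_i)-j\bar\ell(g)\ \le\ u(y_i)+\epsilon\qquad\text{for all $i$ and } j\gg0. \eqno{(\ref{extremal}.2)}$$
Apply (\ref{extremal}.1) to the neighborhood $V$ of $u$ defined by $u'(Y_i)>m\lambda_i$ and $u'(y_i)<u(y_i)+\epsilon$. The upper bound follows by evaluating at a point where $g$ is minimal. On the compact set $\Gamma\setminus V$, the values of $g$ exceed $\bar\ell(g)$ by a fixed amount. Hence $\bar\ell(g^{jm}Y_i)\ge jm\bar\ell(g)+m\lambda_i$ for $j\gg0$, and Proposition \ref{exact} gives the lower bound.

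In particular, for $u\in\Gamma$ and any admissible $(x,y)$,
$$u(Y)\le m\,u(y). \eqno{(\ref{extremal}.3)}$$
Let $\Gamma^0\subset\Gamma$ be the open set where $y_0Y_0$ has finite value. It is nonempty since $\bar\ell(y_0Y_0)<\infty$.
\end{say}

\begin{prop}\label{integral}
Every $u\in\Gamma^0$ is a $\ZZ$-valued (possibly trivial) valuation of $L$, and $u(J_x)=0$ for some $p$-basis $x$ on which $u$ is monomial. Moreover, for all $h_1,\dots,h_r\in L^*$ there is a nonzero $c\in G$ such that
$$ch_i\in G\quad\text{and}\quad\ell(ch_i)=u(ch_i)\qquad\text{for every } i.$$
\end{prop}

\begin{proof}
\emph{Step 1: $u$ is a valuation.} It extends to $G[1/Y_0]\supset k[x^0]$. Assume that its kernel is nonzero. Since $L$ is algebraic over $k(x^0)$, the kernel contains a nonzero polynomial $f\in k[x^0]$; take one of least degree. It is not a $p$th power, so we may assume that $\partial f/\partial x^0_1\neq0$. By minimality, $f_1:=x_1^0\,\partial f/\partial x^0_1$ is not in the kernel.

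Set $x:=(f,x^0_2,\dots,x^0_n)$ and $y:=y_0f_1Y_0^N$ with $N\gg0$. Then $Y=J_xy^m=Y_0(fY_0^N)^m$, so $(x,y)$ is admissible. But $u(y)<\infty$ and $u(Y)=\infty$, contrary to (\ref{extremal}.3).

\emph{Step 2: $a(u)=0$.} By (\ref{extremal}.3), $u(J_x)\le0$ for every $x$, so $a(u)\le0$. The valuation $u$ is nonnegative on the image of $R_0$, which is a finitely generated $k$-algebra. Since $L$ is lc over $R_0$, Proposition \ref{approx} excludes $a(u)<0$.

\emph{Step 3: $u$ is $\ZZ$-valued.} Let $0\ne h\in G$ and $\epsilon>0$. By Step 2 there is an admissible $(x,y)$ with $u(J_x)>-m\epsilon$. Apply (\ref{extremal}.2) to $y_1=y$ and $y_2=hy$, with $\lambda_i=u(y_i)-\epsilon$. Subtracting the two estimates gives
$$\bigl|u(h)-\bigl(\ell(g^jhy)-\ell(g^jy)\bigr)\bigr|\le2\epsilon .$$
As $\ell$ takes integer values and $\epsilon$ is arbitrary, $u(h)\in\ZZ$.

It follows that the supremum defining $a(u)$ is attained: $u(J_x)=0$ for some $x$. By Lemma \ref{good}, $u$ is monomial on $k[x]$.

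\emph{Step 4: $u$ is isolated in $\Gamma$.} Steps 1--3 apply to every $u'\in\Gamma^0$. If $u'$ is close to $u$, then by integrality $u'(J_x)=0$ and $u'(x_i)=u(x_i)$. So $u'$ is also monomial on $k[x]$, and it agrees with $u$ on $k(x)$. A valuation of $k(x)$ has only finitely many extensions to $L$.

\emph{Step 5.} Apply (\ref{extremal}.1) to $V=\{u\}$. For admissible $(x,y)$ and $j\gg0$ we get
$$\bar\ell(g^{jm}Y)=u(g^{jm}Y)=m\,u(g^jy).$$
Proposition \ref{exact} and $\ell\le u$ now give $\ell(g^jy)=u(g^jy)$. Choose $y\in G$ such that all the pairs $(x,yh_i)$ are admissible, and take $c:=g^jy$ with $j\gg0$.
\end{proof}

\begin{say}[Proof of Theorem \ref{link}]
Fix $u\in\Gamma^0$ and let $\tilde u$ be its Gauss extension to $L(s)$ with $\tilde u(s)=1$. It is $\ZZ$-valued and monomial on $k[x,s]$, hence divisorial. It is nonnegative on $\cG$ because $u\ge\ell$. Let $\fq$ denote its center on $\cG$, and also the corresponding primes of $\cR$ and of the models.

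We claim that $\cG_\fq=\cO_{\tilde u}$. Write an element of $\cO_{\tilde u}$ as $P/Q$, where $P,Q\in L[s^{\pm1}]$ and $\tilde u(P)\ge\tilde u(Q)=0$. Every term $hs^i$ of $P$ or $Q$ satisfies $u(h)+i\ge0$. Choose $c$ as in Proposition \ref{integral} for all these coefficients $h$. Then $\ell(ch)\ge u(c)-i$. So $cs^{-u(c)}P$ and $cs^{-u(c)}Q$ lie in $\cG$, and the latter is not in $\fq$. This proves the claim.

Thus $\cR_\fq/(t)$ is a DVR with uniformizer $s$. The maximal ideal of $\cR_\fq$ is therefore generated by the regular sequence $t,s$, and its completion is a regular local ring of dimension 2.

Since $\cO_{\tilde u}$ is essentially of finite type, there is a model $A$ with $D_\fq=\cO_{\tilde u}$. Then $A_\fq$ is an excellent normal local ring of dimension 2. It contains $t,s$ and has the same residue field as $\cR_\fq$. So its completion, a 2-dimensional domain, surjects onto the completion of $\cR_\fq$. This surjection must be an isomorphism. Hence $A_\fq$ is regular with parameters $t,s$, and $D=(t=0)$, $D_w=(s=0)$ there.

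The form $\tilde\sigma$ has poles of order $m$ along these two divisors and no zeros on $\spec A_\fq$. It has no other poles either, since otherwise the blow-up of $\fq$ would have negative log discrepancy. So $\fq$ defines an lc place of $\kappa(\tilde v)$ and an lc place of $\kappa(\tilde w)$, both over $R$, with the same residue. Thus $\kappa(\tilde v)$ and $\kappa(\tilde w)$ have a common source. By Lemma \ref{var}, so do $\kappa(v)$ and $\kappa(w)$. \qed
\end{say}

\section{Sources and springs}

The remaining parts of Theorem \ref{main} follow by applying uniqueness on \'etale neighborhoods.

\begin{lem}\label{etale}
Let $R\to R'$ be an essentially \'etale local homomorphism and $S$ a source of a log field $L$ over $R$. Then $S\otimes_RR'$ is a nonempty finite product of fields. Each of them is a source over $R'$ of a factor of $L\otimes_RR'$.
\end{lem}

\begin{proof}
Let $v$ be an lc place. The ring $\cO_v\otimes_RR'$ is essentially \'etale over $\cO_v$. Hence each factor of $\kappa(v)\otimes_RR'$ is a residue of a factor of $L\otimes_RR'$, and so chains lift.

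Let $v'$ be an lc place over $R'$ of a factor of $S\otimes_RR'$, and $v$ its restriction to $S$. Then $\cO_{v'}$ is a localization of $\cO_v\otimes_RR'$. So $v$ is an lc place of $S$ over $R$, which is impossible.
\end{proof}

\begin{say}[Proof of Theorem \ref{main}]
Set $R:=\cO_{Y,y}$. A chain that starts with an lc place whose center is vertical ends in a vertical source. So (1) is Corollary \ref{unique}. By Lemma \ref{etale}, that corollary also applies after base change to any \'etale neighborhood $R'$ of $R$. In particular,
\begin{quote}
$(*)$ the factors of $S\otimes_RR'$ are isomorphic log fields over $R'$.
\end{quote}

(2) By Corollary \ref{onestep}, $Z$ is an lc center. Every lc place over $R$ starts a chain that ends in $S$, so its center contains $Z$. Each branch of $Z$ in $\spec R'$ is dominated by a factor of $S\otimes_RR'$. By $(*)$ there is only one branch, for every $R'$.

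(3) The field $S$ is also a source at the generic point of $Z$, so we may assume that $y$ is this point. Let $E^s$ be the separable closure of $k(Z)$ in $S$, and choose $R'$ with residue field $E^s$. Write $E^s\otimes_{k(Z)}E^s=\prod E_i$. The factors of $S\otimes_RR'$ are the fields $S\otimes_{E^s}E_i$, and the separable closure of $k(Z)$ in the $i$th factor is $E_i$. One of the $E_i$ is $E^s$. By $(*)$ all of them are, so $E^s/k(Z)$ is Galois.

The factors are now copies of $S$, with the $E^s$-structure twisted by the elements of the Galois group. By $(*)$ again, every element of this group extends to an automorphism of $(S,\sigma_S)$. These automorphisms preserve $E$. So $|\aut(E/k(Z))|$ equals the separable degree of $E/k(Z)$, and $E/k(Z)$ is normal.

(4) Let $S_D$ be a source of $k(D)$ over $\cO_{Y_D,y'}$. It is obtained from $k(X)$ by a chain over $R$. This chain can be continued to a source over $R$, so it is enough to show that $\dim S_D=\dim S$.

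Choose $R'$ such that $Y_D\times_Y\spec R'$ is a disjoint union of local schemes. Let $R'_D$ be the coordinate ring of one that lies over $y'$. By Lemma \ref{etale}, some finite extension $S'$ of $S_D$ is a source over $R'_D$ of a factor of $k(D)\otimes_RR'$. Since $R'_D$ is finite over $R'$, a valuation is over $R'_D$ iff it is over $R'$. So $S'$ is a source of $k(X)\otimes_RR'$ over $R'$. By uniqueness, it is isomorphic to a factor of $S\otimes_RR'$. \qed
\end{say}

\begin{defn}\label{spring}
In the setting of Theorem \ref{main}, the \emph{spring} at $y$ is the normalization $V_y\to Z$ of $Z$ in $E$. Set $G_y:=\aut(E/k(Z))$. By (\ref{main}.2--3), $G_y$ acts transitively on the geometric fibers of $V_y\to Y$ over $y$.
\end{defn}

\section{Applications to slc families}

From now on $\operatorname{char}F\ne2$ and the residue fields of $\Lambda$ are algebraic over finite fields.

\begin{defn}\label{families}
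Let $X$ be flat and projective over $\Lambda$ and demi-normal, that is, $S_2$ and at worst nodal in codimension 1. Let $\Delta$ be an effective $\QQ$-divisor whose support contains no codimension 1 singular point. Let $\bar X$ be the normalization, $\bar D\subset\bar X$ the conductor and $\bar\Delta$ the birational transform of $\Delta$.

We call $(X,\Delta)$ a \emph{locally stable family} if $K_X+\Delta$ is $\QQ$-Cartier and the pair $(\bar X,\bar D+\bar\Delta+\bar X_\fm)$ is lc for every closed fiber $\bar X_\fm$. It is a \emph{stable family} if, in addition, $K_X+\Delta$ is ample. A \emph{stable pair} over $F$ is a projective slc pair with ample log canonical class.

The lc condition implies that $\bar D+\bar\Delta$ has no vertical components. The nodes define an involution $\tau$ of $(\bar D^n,\diff_{\bar D^n}\bar\Delta)$. Assume that $\mathcal L:=\omega_{\bar X}^{[m]}(m\bar D+m\bar\Delta)$ is a line bundle. Its restriction to $\bar D^n$ is $\omega^{[m]}_{\bar D^n}(m\diff_{\bar D^n}\bar\Delta)$, so $\tau$ acts on it. A section of $\mathcal L^j$ on $\bar X_F$ descends to $X_F$ iff its restriction to $\bar D^n_F$ is $\tau$-invariant \cite[Prop.~5.8]{Kol13}.
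\end{defn}

\begin{notation}\label{rings}
Let $(\bar X,\bar D+\bar\Delta)$ be a locally stable family with $\bar X$ normal, possibly disconnected. Let $\tau$ be an involution of $(\bar D^n,\diff_{\bar D^n}\bar\Delta)$, and assume that $\mathcal L$ is a base point free line bundle. Set
$$A:=\bigoplus_{j\ge0}H^0(\bar X,\mathcal L^j),\qquad A_D:=\bigoplus_{j\ge0}H^0(\bar D^n,\mathcal L^j).$$
Let $B\subset A$ be the subring of sections whose image in $A_D$ is $\tau$-invariant.

Write $C:=\spec A$, $C_D:=\spec A_D$, $Y:=\proj A$ and $Y_D:=\proj A_D$. The natural maps $C_D\to C$ and $Y_D\to Y$ are finite; we denote both by $n$. The complement $C^\times$ of the vertex $\spec A_0$ is the $\mathbb G_m$-torsor of the ample line bundle $\cO_Y(1)$, and $C_D^\times=C^\times\times_YY_D$. The \emph{gluing relation} is the equivalence relation on the geometric points of $C$ generated by $n(c)\sim n(\tau c)$.

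Fix a maximal ideal $\fm\subset\Lambda$ with residue field $k$. On each connected component, $(\bar X,\bar D+\bar\Delta+\bar X_\fm)\to Y$ is a crepant log structure. The components of $\bar X_\fm$ are lc places. So Theorem \ref{main} applies at every point of the closed fiber $Y_\fm$.
\end{notation}

\begin{lem}\label{finite.classes}
Let $\Sigma\subset Y_\fm$ be a finite set of scheme points such that $n(y')\in\Sigma$ implies $n(\tau y')\in\Sigma$. Then the geometric points of $C^\times$ over $\Sigma$ have equivalence classes of bounded size.
\end{lem}

\begin{proof}
For $y\in\Sigma$, the spring $V_y$ is a projective $k$-variety that is finite over $Y$. Set $V_y^\times:=V_y\times_YC^\times$.

Let $y'\in n^{-1}\Sigma$ and choose a source at $y'$. The involution $\tau$ carries it to a source at $\tau y'$. By (\ref{main}.4) and (\ref{main}.1), these are isomorphic to the sources at $n(y')$ and at $n(\tau y')$. Taking the algebraic closure of $k(Z)$ in them, we get a $Y$-morphism $j:V_{n(y')}\to Y_D$ whose image contains $y'$, and an isomorphism $V_{n(y')}\cong V_{n(\tau y')}$ that identifies $n\circ\tau\circ j$ with the map $V_{n(\tau y')}\to Y$. The action of $\tau$ on $C_D$ lifts this isomorphism to
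$$\phi_{y'}:V^\times_{n(y')}\cong V^\times_{n(\tau y')}.$$

Let $\mathcal H$ be the groupoid, with objects $V_y^\times$ for $y\in\Sigma$, generated by the $\phi_{y'}$ and the finite groups $G_y$. It has finitely many objects and generators, so its stabilizers are finitely generated. Each stabilizer consists of automorphisms of a projective $k$-variety together with an ample line bundle, so it embeds in some $\mathrm{GL}_N(k)$. As $k$ is algebraic over a finite field, the stabilizers are finite. Hence $\mathcal H$ is finite.

Let $c$ be a geometric point of $C_D^\times$ over $y'$. It lifts to $V^\times_{n(y')}$ through $j$. This is a lift of $n(c)$, and $\phi_{y'}$ maps it to a lift of $n(\tau c)$. By Definition \ref{spring}, any two lifts of $n(c)$ differ by an element of $G_{n(y')}$. So every equivalence class is contained in the image of one $\mathcal H$-orbit.
\end{proof}

\begin{thm}\label{finite}
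In the setting of Notation \ref{rings}, assume that $A\otimes F$ is finite over $B\otimes F$. Then $A$ is finite over $B$.
\end{thm}

\begin{proof}
Let $W_N\subset C\times_\Lambda C$ be the set of pairs that are joined by at most $N$ generating identifications. It is closed and finite over both factors. Let $C_N\subset C$ be the set of points whose geometric equivalence class has more than $N$ elements. This is the set over which $W_N$ has more than $N$ geometric points. So $C_N$ is constructible, and it is a union of classes.

Over $F$, each class lies in a fiber of the finite map $C_F\to\spec(B\otimes F)$. Classes in the vertex are bounded, since the vertex is finite over $\Lambda$. So for large $N$ the set $C_N$ lies in finitely many closed fibers of $C^\times$.

If $C_N$ is not empty, its scheme points of maximal dimension form a finite set. This set is stable under the relation, because finite maps preserve dimension. By Lemma \ref{finite.classes}, these points do not lie in $C_{N'}$ for $N'\gg0$. By descending induction on the dimension, $C_N=\emptyset$ for some $N$. Thus the gluing relation equals $W:=W_N$. With its reduced structure, $W$ is a finite set-theoretic equivalence relation.

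The geometric quotient of $C_F$ by $W_F$ exists, since the relation is defined over $\spec(B\otimes F)$ and $C_F$ is finite over that scheme \cite[Lemma 17]{Kol12}. Now we use \cite[Thm.~1.4]{Wit}: over an excellent base, a finite set-theoretic equivalence relation on a separated algebraic space of finite type has a separated geometric quotient of finite type, provided that it has one after tensoring with $\QQ$. We obtain a finite surjection $C\to Q:=C/W$.

By Chevalley's theorem for algebraic spaces \cite[III.4.1]{Knu}, $Q$ is affine. Since $C_D$ is reduced, functions on $Q$ pull back to elements of $B$. Hence $A$ is finite over $B$.
\end{proof}

\begin{say}[Proof of Theorem \ref{semiample}]
Only sufficiency needs proof. Choose $m$ such that $\omega_X^{[m]}(m\Delta)$ is a line bundle that is base point free on $\bar X$ and on $X_F$. Then $B\otimes F$ is its section ring on $X_F$, so $A\otimes F$ is finite over $B\otimes F$. By Theorem \ref{finite}, the elements of $B$ of positive degree have no common zeros on $\bar X$.

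These elements are sections on $X_F$ and on the normal locus of $X$. Together these cover all points of codimension at most 1. As $X$ is $S_2$, they are sections on $X$. So $K_X+\Delta$ is semi-ample.

If $\operatorname{char}F=0$, semi-ampleness on $\bar X_F$ implies semi-ampleness on $X_F$ by \cite{FG,HX}. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{glue}]
The normalization of a stable family is a stable family. Conversely, let $(X_F,\Delta_F)$ be a stable pair whose normalization extends to a stable family $(\bar X,\bar D+\bar\Delta)$. Take $m$ sufficiently divisible.

First we extend the involution $\tau$ from $\bar D^n_F$ to $\bar D^n$. Work near a closed fiber, with uniformizer $\pi$, and let $\sigma$ be a local generator of $\mathcal L$ on $\bar D^n$. By Lemma \ref{adj}, $a(u,\pi^{-m}\sigma)\ge0$ for every divisorial valuation $u$ centered on this fiber. For the components of the fiber equality holds, because the different is effective \cite[Prop.~4.5]{Kol13}. Therefore a section $\vartheta$ of $\mathcal L^j$ on $\bar D^n_F$ extends over the fiber iff the $mj$-canonical form $\pi^{-mj}\vartheta$ has nonnegative log discrepancy at every divisorial valuation $u$ with $u(\pi)>0$. This condition is birationally invariant. So $\tau$ acts on $A_D$, and hence on $\bar D^n=\proj A_D$, preserving the different.

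The ring $B\otimes F$ is the $m$th Veronese subring of the log canonical ring of $(X_F,\Delta_F)$. By Theorem \ref{finite}, $A$ is finite over $B$. So $B$ is finitely generated, and $X:=\proj B$ is flat and projective over $\Lambda$ with generic fiber $X_F$. The map $\bar X\to X$ is finite. It is an isomorphism away from $\bar D$, since $B$ contains the ideal $\ker(A\to A_D)$ of $A$. Thus $\bar X$ is the normalization of $X$.

A local function on $\bar X$ comes from $X$ iff it is $\tau$-invariant on $\bar D^n$. This can be checked at the generic points of $\bar D^n$, so $X$ is $S_2$. Let $U\subset X$ be the union of $X_F$ and the complement of the image of $\bar D$. It contains all points of codimension 1, so $X$ is demi-normal with conductor $\bar D$.

Let $\Delta$ be the closure of $\Delta_F$. For sufficiently divisible $j$, the ample line bundle $\cO_X(j)$ agrees with $\omega_X^{[mj]}(mj\Delta)$ on $U$, hence everywhere. So $(X,\Delta)$ is a stable family. This proves the first assertion.

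Finally, assume that $\operatorname{char}F=0$. By \cite[Thm.~23]{Kol16} (see also \cite[Thm.~5.13]{Kol13}), the generic fiber of $(\bar X,\bar D+\bar\Delta,\tau)$ is the normalization of a unique stable pair over $F$. The first assertion extends this pair to a stable family with normalization $\bar X$. The extension is unique, since it is $S_2$ and is determined on $U$. \qed
\end{say}

\end{document}
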